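# A 1.35-Approximation Algorithm for Nash Social Welfare under Additive Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $1.35$-approximation algorithm for maximizing Nash social welfare with additive valuations. The same bound holds for the integrality gap of the configuration LP. The best ratio known before was $e^{1/e}-c\approx 1.4447$, with $c$ about $10^{-80}$ [Vis26a].

## 1 Introduction

A set $G$ of indivisible goods is to be divided among a set $N$ of $n$ agents, where agent $i$ has an additive valuation $v_i:2^G\to\mathbb R_{\ge0}$. We seek an allocation $Z=(Z_1,\dots,Z_n)$ that maximizes the Nash social welfare $\mathrm{NSW}(Z)=\big(\prod_i v_i(Z_i)\big)^{1/n}$.

This objective is a standard compromise between fairness and efficiency [CKM+19], but its approximability is not settled. The first constant ratio is due to Cole and Gkatzelis [CG15]. It was improved to $2$ in [CDG+17] and to $e^{1/e}+\varepsilon$ by Barman, Krishnamurthy and Vaish [BKV18]. Viswanathan [Vis26a] recently showed that $e^{1/e}$ is not the right answer. His randomized algorithm has ratio $e^{1/e}-c$, where he estimates $c$ at $10^{-80}$ and expects that his technique cannot give more than $0.001$. On the negative side, it is NP-hard to beat $1.069$ [GHM18], and unique-games-hard to beat $1.076$ [Vis26b].

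We lower the ratio by more than $0.09$. Let $\mathrm{LP}^*$ denote the optimum of the configuration LP (Section 2.1), which is at least the logarithm of the maximum Nash welfare.

**Theorem 1.1.** *There is a deterministic polynomial-time algorithm that, for additive valuations, returns an allocation $Z$ with $\ln \mathrm{NSW}(Z)\ge \mathrm{LP}^*-0.3$. In particular, its approximation ratio and the integrality gap of the configuration LP are at most $e^{0.3}<1.35$.*

Bei, Feng, Hu, Li and Zhang [BFH+26] showed that this integrality gap is at least $2^{1/4}\approx1.189$, so it now lies in $[2^{1/4},1.35)$. We do not determine its exact value. They also showed that the gap for *weighted* Nash welfare is exactly $e^{1/e}$, so Theorem 1.1 does not extend to arbitrary weights.

### 1.1 Overview of Proof

Our algorithm computes two allocations and returns the better one. The first is the market equilibrium $X$ of [BKV18]. After scaling, no agent values a good above its price, and every agent values its own goods at exactly their prices. Each bundle is worth at least $1$, and at most $1$ once its most expensive good is removed.

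The allocation $X$ loses a factor $e^{1/e}$ in the following situation. A $1-1/e$ fraction of the agents own one very expensive good together with cheap goods of total price $1$, which add almost nothing to their utility. The other agents have utility $1$, although there are enough cheap goods to give each of them $e$.

The remedy in [Vis26a] is to round the large goods of an LP solution with negative correlation, and then to move small goods to the agents who received no large good. This meets two obstacles. Agents can disagree about which goods are large, and an agent can end up with nothing, which makes the Nash welfare zero. That paper overcomes them only for LP solutions extremely close to the worst case.

Our main idea is to use the market equilibrium inside the rounding. Its prices give all agents a common definition of large goods. Moreover, the cheap goods that $X$ wastes can serve as insurance.

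Concretely, each agent gets a *reserve*, which is a set of small goods from its market bundle. We round the large goods according to the LP. An agent who receives one releases its reserve. Every other agent keeps its reserve and bids on the remaining goods of one of its LP configurations. Some reserves are tiny or empty, so an agent can still fare badly. We repair this by moving large goods back to their market owners along an alternating path. Bids are capped in terms of prices, and the cap makes the repair free in our accounting. The result is the second allocation.

We analyze a weighted average of the two allocations. We attach a charge to each good, collect it from the good's market owner, and pay it to the LP configurations that use the good. After these transfers, every agent loses at most $0.2994$ in logarithmic terms. By convexity, this has to be checked for only four values of the reserve.

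### 1.2 Other Related Work

The configuration LP for Nash welfare is due to Feng and Li [FL25], who used it to get the ratio $e^{1/e}+\varepsilon$ for weighted agents. Feng, Hu and Li [FHL26] obtain that ratio from a compact convex program whose unweighted integrality gap is exactly $e^{1/e}$. The weighted ratio improves to $\sqrt2+\varepsilon$ for lexicographic valuations [AVY26]. See [LV21, GHL+23, BFH+26] for submodular valuations.

Several of our tools are borrowed. Matching the large goods at random before allocating the small ones appears in [AS10] for max-min allocation, in [KMN+15] for budgeted allocation, and in [FHLZ25, Vis26a] for Nash welfare. We round the matching by pipage rounding [AS04, GKPS06, CCPV11]. Awarding each good to the highest of independently drawn bids, at a loss of $1-1/e$, is standard for the generalized assignment problem and XOS welfare [FGMS06, DS06]. Our repair step is modeled on the rematching arguments of [GHV21, LV21, GHL+23], with the market equilibrium in place of their initial matching.

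### 1.3 Organization

Section 2 states the two results we use as black boxes. Section 3 defines reserves, bids and plans. Section 4 gives the rounding algorithm and Section 5 analyzes it. Section 6 proves Theorem 1.1.

## 2 Preliminaries

We write $v_i(g)$ for $v_i(\{g\})$. For any function $f$ on goods, we write $f(S)=\sum_{g\in S}f(g)$. Input values are nonnegative integers, and goods that nobody values are discarded. We assume that the maximum Nash welfare is positive, which can be tested by bipartite matching.

### 2.1 The configuration LP

The configuration LP maximizes $\mathrm{LP}(y)=\frac1n\sum_{i,S}y_{i,S}\ln v_i(S)$ over $y\ge0$, subject to

$$\sum_{S\subseteq G}y_{i,S}=1\quad(i\in N),\qquad\qquad \sum_{i\in N}\sum_{S\ni g}y_{i,S}\le1\quad(g\in G).$$

A *configuration* is a pair $(i,S)$ with $y_{i,S}>0$. We only consider solutions of finite value, so every configuration has $v_i(S)>0$.

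**Theorem 2.1** ([FL25]). *For every $\varepsilon>0$, a rational feasible $y$ with $\mathrm{LP}(y)\ge\mathrm{LP}^*-\ln(1+\varepsilon)$ can be computed deterministically, as a list of its nonzero entries, in time polynomial in the input size and $1/\varepsilon$.*

### 2.2 Market equilibria

The algorithm of [BKV18] computes an integral Fisher market equilibrium that is approximately price envy-free up to one good. Its guarantee is as follows.

**Theorem 2.2** ([BKV18]). *Let $\varepsilon>0$ be small, and obtain $\hat v$ by rounding every positive value up to a power of $1+\varepsilon$. In deterministic time polynomial in the input size and $1/\varepsilon$, one can compute a partition $X$ of $G$, prices $p(g)>0$ and numbers $\beta_i>0$ such that:*

1. *$\hat v_i(g)\le\beta_i\,p(g)$ for all $i$ and $g$, with equality if $g\in X_i$;*
2. *$p(X_k)-\max_{g\in X_k}p(g)\le(1+3\varepsilon)\,p(X_i)$ for all agents $i,k$ with $X_k\neq\emptyset$.*

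Given a partition $X$ and prices $p$, let $t_i$ denote a most expensive good of $X_i$. We call $(X,p)$ a *normalized market* for the valuations $v$ if:

- **(M1)** $v_i(g)\le p(g)$ for all $i$ and $g$, with equality if $g\in X_i$;
- **(M2)** $p(X_i)\ge1$ and $p(X_i\setminus\{t_i\})\le1$ for all $i$.

**Lemma 2.3.** *In polynomial time one can compute additive valuations $v'$, a normalized market for $v'$, and numbers $s_i>0$ such that $s_iv_i(g)\le v_i'(g)\le e^{4\varepsilon}s_iv_i(g)$ for all $i$ and $g$.*

*Proof.* Apply Theorem 2.2. No bundle is empty. Otherwise, by property 2, every bundle would have at most one good, so there would be fewer than $n$ goods and the maximum Nash welfare would be zero.

Scale the prices so that $\min_ip(X_i)=1/(1+3\varepsilon)$, and scale each $\hat v_i$ so that (M1) holds. By property 2, $p(X_i\setminus\{t_i\})\le1$ for all $i$. Now take each agent $i$ with $p(X_i)<1$, and multiply both $p(g)$ and $\hat v_i(g)$ by $1/p(X_i)$ for all $g\in X_i$. This preserves (M1) and establishes (M2). Apart from the scaling, each value has grown by a factor of at most $(1+\varepsilon)(1+3\varepsilon)\le e^{4\varepsilon}$. ∎

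In Sections 3–5 we fix a normalized market $(X,p)$ for $v$ and a feasible LP solution $y$.

### 2.3 The constants

The algorithm uses the constants $\lambda=0.61$ and $\rho=0.54$. The analysis also uses

$$w=0.45,\qquad u=1-w=0.55,\qquad \kappa=0.292,$$

$$\alpha=w\left(1-\tfrac1e\right)\approx0.284454,\qquad \mu=\alpha\lambda\approx0.173517,\qquad \nu=\kappa+\mu\approx0.465517.$$

## 3 Reserves, Bids and Plans

In this section, we define the objects that the rounding algorithm works with.

**Definition 3.1 (Rich Agents and Large Goods).** Agent $i$ is *rich* if $p(t_i)>5/2$ or $p(X_i)>3$, and *poor* otherwise. The goods $t_i$ of the rich agents are *large*. All other goods are *small*.

By (M2), every large good has price greater than $2$.

**Definition 3.2 (Reserves).** The *reserve* of a rich agent is $R_i=X_i\setminus\{t_i\}$. For a poor agent, list $X_i$ in order of decreasing price, and let $R_i$ be the shortest prefix of price at least $1$. We write $r_i=p(R_i)=v_i(R_i)$.

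Reserves are disjoint and consist of small goods.

**Observation 3.3.** *If $i$ is rich, then $r_i\in[0,1]$. If $i$ is poor, then $r_i\in[1,5/2]$ and $\ln r_i-\lambda r_i\ge\ln\rho$.*

*Proof.* The first claim is (M2). For a poor agent, either $p(t_i)\ge1$ and $r_i=p(t_i)\le5/2$, or all its goods have price below $1$ and $r_i<2$. The concave function $\ln r-\lambda r$ is at least $-0.61>\ln\rho$ at both $r=1$ and $r=5/2$. ∎

**Definition 3.4 (Heavy and Light Configurations).** A configuration $(i,S)$ is *heavy* if $S$ contains a large good $g$ with $v_i(g)>1$. In that case, $\ell(i,S)$ denotes a large good of $S$ that $i$ values most. All other configurations are *light*.

Bids are defined through the following increasing function, which replaces the logarithm near zero:

$$\psi(t)=\begin{cases}\ln\rho-\lambda(\rho-t)&\text{if }0\le t\le\rho,\\ \ln t&\text{if }t\ge\rho.\end{cases}$$

For $r,x\ge0$, let $B_r(x)=\min\{\lambda x,\ \psi(r+x)-\psi(r)\}$.

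**Definition 3.5 (Bids).** Let $(i,S)$ be light and let $x=v_i(S\setminus R_i)$. Its *slope* is $\sigma=B_{r_i}(x)/x\in[0,\lambda]$, with $\sigma=0$ if $x=0$. Its *bid* is $b_{i,S}(g)=\sigma v_i(g)$ on each small good $g\in S\setminus R_i$, and $0$ on every other good.

**Lemma 3.6.**

1. *The function $B_r$ is concave, and $B_r(x)$ always equals $\lambda x$ or $\ln(r+x)-\psi(r)$.*
2. *Every bid satisfies $0\le b_{i,S}(g)\le\lambda p(g)$.*
3. *For every light $(i,S)$ and every $Y\subseteq S\setminus R_i$, we have $\psi(r_i)+b_{i,S}(Y)\le\psi\big(v_i(R_i\cup Y)\big)$.*

*Proof.* (1) If $r\ge\rho$, then $B_r$ is the minimum of these two concave functions. If $r<\rho$, then $\psi(r+x)-\psi(r)=\lambda x$ for $x\le\rho-r$. From there on it equals the concave function $\ln(r+x)-\psi(r)$, whose initial slope $1/\rho$ exceeds $\lambda$. So $B_r$ follows the line $\lambda x$ until this function crosses it from above, and follows the function afterwards.

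(2) This follows from $\sigma\le\lambda$ and (M1).

(3) The function $D(t)=\psi(r_i+t)-\psi(r_i)-\sigma t$ satisfies $D(0)=0$ and $D(x)\ge0$. It is nondecreasing while $r_i+t\le\rho$, and concave afterwards. Hence $D\ge0$ on $[0,x]$. Take $t=v_i(Y)$. ∎

**Definition 3.7 (Plans).** A *plan* consists of a matching $M$ between agents and large goods, and a light configuration $(i,S_i)$ for each unmatched agent $i$. Each unmatched agent keeps its reserve. Every small good that is not kept in this way is *won* by the unmatched agent with the highest positive bid on it, if there is one, with ties broken arbitrarily. The *value* of the plan is

$$\sum_{(i,g)\in M}\ln v_i(g)+\sum_{i\text{ unmatched}}\psi(r_i)+\big(\text{sum of the winning bids}\big).$$

## 4 The Main Algorithm

In this section, we turn $y$ into an allocation. Steps 1 and 2 find a plan of high value, and Step 3 converts the plan into an allocation without loss.

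For each agent $i$ and large good $g$, let $z^0_{ig}$ be the total mass $y_{i,S}$ of the heavy configurations with $\ell(i,S)=g$. Let $q_i=1-\sum_gz^0_{ig}$ be the total mass of the light configurations of $i$.

Call a nonnegative matrix $z$ *admissible* if its support lies in that of $z^0$, its row and column sums are at most $1$, and $q_i(z):=1-\sum_gz_{ig}$ is zero whenever $q_i=0$. The matrix $z^0$ is admissible.

For admissible $z$, consider the following experiment. Independently, each agent $i$ becomes *active* with probability $q_i(z)$. An active agent draws a light configuration $(i,S)$ with probability $y_{i,S}/q_i$. For a small good $g$, let $A_g(z)$ be the expected highest bid on $g$, counted as zero when $g$ lies in the reserve of an active agent. Our potential is

$$\Phi(z)=\sum_{i,g}z_{ig}\ln v_i(g)+\sum_iq_i(z)\,\psi(r_i)+\sum_{g\text{ small}}A_g(z).$$

Let $\pi_i(t)$ be the probability that a configuration drawn by $i$ bids more than $t$ on $g$, and set $\pi_i=0$ if $q_i=0$. An agent never bids on its own reserve. So for $g\in R_k$,

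$$A_g(z)=\big(1-q_k(z)\big)\int_0^\infty\Big(1-\prod_{i\ne k}\big(1-q_i(z)\pi_i(t)\big)\Big)\,dt.\tag{1}$$

If $g$ lies in no reserve, the first factor is absent and the product runs over all agents. The integrand is a step function with polynomially many steps, so $\Phi$ can be evaluated in polynomial time.

### 4.1 Step 1: Rounding the Large Goods

**Lemma 4.1.** *An integral admissible $z$ with $\Phi(z)\ge\Phi(z^0)$ can be found in polynomial time.*

*Proof.* By (1), each $A_g$ is a multilinear function of the numbers $q_i(z)$, and all its mixed second derivatives are nonpositive. Hence $A_g$ is linear when one of these numbers varies. It is convex when two of them vary in opposite directions.

Start from $z=z^0$, and consider the bipartite graph of the fractional entries of $z$. While it has an edge, choose a cycle, or a path between two leaves if there is no cycle. Add $+\theta$ and $-\theta$ alternately along it, where $\theta$ ranges over the largest interval that keeps all entries in $[0,1]$.

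Only the row or column sums of the two leaves can change. The sum at a leaf equals its single fractional entry, so it stays in $[0,1]$. Also, an agent with $q_i(z)=0$ is never a leaf. Thus $z$ remains admissible.

If both leaves are agents, the path has even length, and their values $q_i(z)$ move in opposite directions. So in every case $\Phi$ is convex in $\theta$. We move to the endpoint of the interval at which $\Phi$ is larger. This does not decrease $\Phi$, and it makes one more entry integral. ∎

### 4.2 Step 2: Choosing the Configurations

**Lemma 4.2.** *A plan of value at least $\Phi(z^0)$ can be found in polynomial time.*

*Proof.* The matrix $z$ of Lemma 4.1 is a matching, and exactly the unmatched agents are active. So $\Phi(z)$ is the expected value of the plan in which these agents draw their configurations independently. Fix the configurations one at a time by the method of conditional expectations, which can be evaluated as in (1). ∎

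### 4.3 Step 3: Repairing the Plan

The value of a plan can overstate its log Nash welfare, because $\psi(t)>\ln t$ for small $t$. We now correct this.

**Lemma 4.3.** *Given a plan, one can find in polynomial time an allocation $Z$ such that $\sum_i\ln v_i(Z_i)$ is at least the value of the plan.*

*Proof.* We maintain an allocation with two kinds of agents.

- A *matched* agent holds one large good $g$ and has *score* $\ln v_i(g)$.
- An *unmatched* agent holds $R_i$ and a set $Y_i$ of goods that it has won. Its score is $\psi(r_i)$ plus its bids on $Y_i$.

Initially the allocation is the one given by the plan, and the scores add up to the plan's value. By Lemma 3.6(3), an unmatched agent with utility $t$ has score at most $\psi(t)$. So if every unmatched agent has utility at least $\rho$, each score is at most the logarithm of the utility, and we are done.

Otherwise, let $i_0$ be an unmatched agent with utility below $\rho$. Its score is below $\ln\rho$, and it is rich because poor agents have $r_i\ge1$. Given a rich agent $i_h$, let $i_{h+1}$ be the current holder of the large good $t_{i_h}$. Stop when this good has no holder or its holder is poor. No agent appears twice: $i_0$ holds no large good, and each later agent holds exactly one, which determines its predecessor.

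Let $i_0,\dots,i_k$ be the rich agents in the sequence. Each $i_h$ gives up what it holds and becomes matched to $t_{i_h}$. If the sequence ends in a poor agent $j$, then $j$ becomes unmatched with $Y_j=\emptyset$, and takes back $R_j$ from the agents who won those goods.

The total score changes in three ways.

- Each good $t_{i_h}$ now contributes $\ln p(t_{i_h})>0$. Before, it contributed nothing or, by (M1), at most this amount.
- If $j$ exists, its new score is $\ln r_j$, and by Lemma 3.6(2) the other agents lose at most $\lambda r_j$ in total. The net change is at least $\ln\rho$ by Observation 3.3. If $j$ does not exist, the change is $0>\ln\rho$.
- The old score of $i_0$, which was below $\ln\rho$, is removed.

So the total score does not decrease. The number of unmatched rich agents drops by one, so the process ends within $n$ rounds. ∎

## 5 Analysis

In this section, we show that the market allocation or the plan is good.

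**Theorem 5.1.**

$$\sum_{i,S}y_{i,S}\ln v_i(S)\ \le\ u\sum_i\ln v_i(X_i)+w\,\Phi(z^0)+0.2994\,n.$$

### 5.1 Lower Bounding the Potential

We first distribute $w\Phi(z^0)$ among the configurations. For $q\in[0,1]$, let

$$\delta(q)=\frac{w\lambda}{e}\,(1-q)\big(1+(e-2)q\big),$$

so that $0\le\delta(q)\le\mu(1-q)$. Define

$$\mathrm{gain}(i,S)=\begin{cases}w\ln v_i(\ell(i,S))&\text{if }(i,S)\text{ is heavy},\\[2pt] w\psi(r_i)-\mu r_i+\alpha\,b_{i,S}(S)+\big(\mu-\delta(q_i)\big)v_i(S\cap R_i)&\text{if }(i,S)\text{ is light}.\end{cases}$$

Informally, a light configuration wins a $1-1/e$ fraction of its bids and pays $\mu r_i$ for withholding its reserve. It gets a partial refund for the reserve goods that the LP had assigned to it anyway.

**Lemma 5.2.** $w\,\Phi(z^0)\ge\sum_{i,S}y_{i,S}\,\mathrm{gain}(i,S)$.

*Proof.* Fix a small good $g$, and let $\bar b=\sum_{(i,S)\text{ light}}y_{i,S}\,b_{i,S}(g)$. If $g\in R_k$, let $q=q_k$, and let $\xi\le q$ be the mass of the light configurations of $k$ that contain $g$. If $g$ lies in no reserve, let $q=\xi=0$. We claim that

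$$wA_g(z^0)\ \ge\ \alpha\bar b-\mu q\,p(g)+\big(\mu-\delta(q)\big)\,\xi\,p(g).\tag{2}$$

The configurations with a positive bid on $g$ have total mass at most $L=1-\xi$. If $L=0$, both sides of (2) vanish, so assume $L>0$. Put $\Pi(t)=\sum_iq_i\pi_i(t)\le L$. By concavity of $1-e^{-x}$,

$$1-\prod_i\big(1-q_i\pi_i(t)\big)\ \ge\ 1-e^{-\Pi(t)}\ \ge\ \frac{1-e^{-L}}{L}\,\Pi(t).$$

Since $\int_0^\infty\Pi(t)\,dt=\bar b$, formula (1) gives

$$A_g(z^0)\ge\theta\bar b,\qquad\text{where }\theta=(1-q)\,\frac{1-e^{-L}}{L}.$$

Let $a=1-1/e$. As $1-q\le L\le1$, we have $\theta\le a$. Lemma 3.6(2) gives $\bar b\le\lambda p(g)L$. Therefore

$$A_g(z^0)\ge a\bar b-(a-\theta)L\cdot\lambda p(g).$$

A direct computation shows that

$$(a-\theta)L=a(q-\xi)+(1-q)\,\frac{e^\xi-1}{e}.$$

Finally, $e^\xi-1\le\xi\big(1+(e-2)q\big)$, because $(e^\xi-1)/\xi$ is convex on $[0,1]$ and $\xi\le q$. Multiplying by $w$ proves (2).

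Now sum (2) over the small goods. For the goods of $R_i$, the terms $q\,p(g)$ add up to $\sum_{S\text{ light}}y_{i,S}\,r_i$. By (M1), the terms $\xi\,p(g)$ add up to $\sum_{S\text{ light}}y_{i,S}\,v_i(S\cap R_i)$. Adding $w$ times the first two sums of $\Phi(z^0)$ gives the lemma. ∎

### 5.2 The Charges

We give each good a positive *charge*:

$$\omega(g)=\kappa\,p(g)\ \text{ if $g$ is small},\qquad\qquad \omega(t_i)=u\ln\!\big(p(t_i)+\max\{r_i,\tfrac12\}\big)\ \text{ if $i$ is rich}.$$

By Definition 3.1 and (M1), every large good $g$ and every agent $i$ satisfy

$$\omega(g)\ \ge\ \Omega\big(v_i(g)\big)\ >\ 0.604,\qquad\text{where }\Omega(t)=u\ln\max\{3,\ t+\tfrac12\}.\tag{3}$$

Define

$$h_i=\omega(X_i)-u\ln v_i(X_i),\qquad\qquad \mathrm{loss}(i,S)=\ln v_i(S)-\mathrm{gain}(i,S)-\omega(S).$$

Since $y$ is feasible and $X$ is a partition, $\sum_{i,S}y_{i,S}\,\omega(S)\le\omega(G)=\sum_i\omega(X_i)$. Together with Lemma 5.2, this reduces Theorem 5.1 to showing that

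$$h_i+\sum_Sy_{i,S}\,\mathrm{loss}(i,S)\le0.2994\qquad\text{for every agent }i.\tag{4}$$

We bound $h_i$ first. Let

$$H(r)=\begin{cases}\kappa r+u\max\big\{0,\ \ln\frac{3}{r+5/2}\big\}&\text{if }0\le r\le1,\\[4pt] \max\{\kappa r-u\ln r,\ \ 3\kappa-u\ln3\}&\text{if }1\le r\le5/2.\end{cases}$$

Both formulas give $H(1)=\kappa$, and each is convex in $r$.

**Lemma 5.3.** $h_i\le H(r_i)$ *for every agent $i$.*

*Proof.* If $i$ is poor, then $h_i=\kappa P-u\ln P$ with $P=p(X_i)\in[r_i,3]$, and this expression is convex in $P$. If $i$ is rich, then

$$h_i=\kappa r_i+u\ln\frac{p(t_i)+\max\{r_i,1/2\}}{p(t_i)+r_i}.$$

The logarithm vanishes when $r_i\ge1/2$. When $r_i<1/2$, being rich forces $p(t_i)>5/2$, and the logarithm is decreasing in $p(t_i)$. ∎

### 5.3 Heavy Configurations

**Lemma 5.4.** *Every heavy configuration has $\mathrm{loss}(i,S)\le0$.*

*Proof.* Let $t=v_i(\ell(i,S))>1$. We must show that $\ln v_i(S)-w\ln t\le\omega(S)$.

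Call a good of $S\setminus\{\ell(i,S)\}$ *major* if it is large and $i$ values it above $2$, and *minor* otherwise. Every minor good satisfies $\omega(g)\ge\kappa v_i(g)$, by (M1) if it is small and by (3) if it is large. Let $x$ be the total value of the minor goods.

**Case 1: there is no major good.** It suffices to show that $\ln(t+x)-\kappa x-w\ln t\le\Omega(t)$. If $t\ge1/\kappa$, the left side is at most $u\ln t\le\Omega(t)$. Otherwise, it is at most the convex function

$$\phi(t)=\kappa t-1-\ln\kappa-w\ln t.$$

The function $\Omega$ is concave on $[1,5/2]$ and on $[5/2,1/\kappa]$, so it suffices to compare $\phi$ with $\Omega$ at three points. We have $\phi(1)<0.524$, $\phi(5/2)<0.549$ and $\phi(1/\kappa)=u\ln(1/\kappa)$. Each is below the corresponding value of $\Omega$.

**Case 2: there is a major good.** Let $t'\in(2,t]$ be the largest value of a major good. Start with this good and $\ell(i,S)$, and add the other goods of $S$. Each further major good raises the logarithm of the value by at most $\ln\frac32$, which is less than its charge. The minor goods raise it by at most $x/4\le\kappa x$.

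It remains to show that $\ln(t+t')-w\ln t\le\Omega(t)+\Omega(t')$. We have

$$\ln(t+t')-w\ln t-\Omega(t)\ \le\ \ln\Big(1+\frac{t'}{t}\Big)-u\ln\Big(1+\frac1{2t}\Big)\ \le\ \ln2-u\ln\Big(1+\frac1{2t'}\Big),$$

because the middle expression is increasing in $1/t$. Moreover, the product $\max\{3,t'+\frac12\}\cdot\big(1+\frac1{2t'}\big)$ is minimized at $t'=5/2$, where it equals $3.6$. Since $u\ln3.6>0.704>\ln2$, the right side is at most $\Omega(t')$. ∎

### 5.4 Light Configurations

Let $K=\max_{t>0}\big[(1-\alpha)\ln t-\kappa t\big]=(1-\alpha)\big(\ln\frac{1-\alpha}{\kappa}-1\big)$, and define

$$\begin{aligned}
f_1(r)&=-1-\ln\nu-w\psi(r)+\mu r,\\
f_2(r)&=K-(w-\alpha)\psi(r),\\
f_3(r)&=\max_{x>0}\big[\ln x-\alpha\ln(r+x)-\kappa x\big]-(w-\alpha)\psi(r)+\mu r.
\end{aligned}$$

**Lemma 5.5.** *Let $(i,S)$ be light, and write $r=r_i$ and $\delta=\delta(q_i)$. Then*

$$\mathrm{loss}(i,S)\le\max\{f_1(r)+\delta r,\ \ f_2(r)+\delta r,\ \ f_3(r)\}.$$

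*Proof.* Let $s=v_i(S\cap R_i)\le r$ and $x=v_i(S\setminus R_i)$, and let $\sigma$ be the slope of $(i,S)$. The goods of $S\cap R_i$ have total charge $\kappa s$. Every $g\in S\setminus R_i$ satisfies

$$\omega(g)+\alpha\,b_{i,S}(g)\ge(\kappa+\alpha\sigma)\,v_i(g).$$

For small $g$, this follows from (M1). For large $g$, it holds because $v_i(g)\le1$ and $\omega(g)>0.604>\nu\ge\kappa+\alpha\sigma$. As $\sigma x=B_r(x)$, we obtain

$$\mathrm{loss}(i,S)\ \le\ F(s,x):=\ln(s+x)-(\nu-\delta)s-\kappa x-\alpha B_r(x)-w\psi(r)+\mu r.$$

Fix the sum $s+x$. By Lemma 3.6(1), $F$ is then convex in $x$. So its maximum over $0\le s\le r$ and $x\ge0$ is attained at a point with $x=0$, $s=r$ or $s=0$. At that point, one of the following holds.

- $B_r(x)=\lambda x$, which includes the case $x=0$. Then
$$F=\ln(s+x)-\nu(s+x)+\delta s-w\psi(r)+\mu r\le f_1(r)+\delta r.$$
- $B_r(x)=\ln(r+x)-\psi(r)$ and $s=r$. Then
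$$F=(1-\alpha)\ln(r+x)-\kappa(r+x)-(w-\alpha)\psi(r)+\delta r\le f_2(r)+\delta r.$$
- $B_r(x)=\ln(r+x)-\psi(r)$ and $s=0$. Then $F\le f_3(r)$ by definition. ∎

### 5.5 Proof of Theorem 5.1

The light configurations of agent $i$ have total mass $q_i$. By Lemmas 5.3–5.5, inequality (4) follows if, for all $q\in[0,1]$ and $r\in[0,5/2]$,

$$H(r)+q\max\big\{f_1(r)+\delta(q)r,\ \ f_2(r)+\delta(q)r,\ \ f_3(r)\big\}\le0.2994.\tag{5}$$

The function $\psi$ is concave on $[0,\rho]$ and on $[\rho,\infty)$, and $w>\alpha$. The first term of $f_3$ is a maximum of convex functions of $r$. Hence, for fixed $q$, the left side of (5) is convex in $r$ on each of $[0,\rho]$, $[\rho,1]$ and $[1,5/2]$. It therefore suffices to check $r\in\{0,\rho,1,5/2\}$.

The table gives upper bounds at these points. It uses the following values:

$$-1-\ln\nu\approx-0.235394,\qquad K\approx-0.074208,\qquad w-\alpha\approx0.165546,$$

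$$\psi(0)\approx-0.945586,\qquad\psi(\rho)\approx-0.616186,\qquad\psi(5/2)\approx0.916291.$$

| | $r=0$ | $r=\rho$ | $r=1$ | $r=5/2$ |
|---|---|---|---|---|
| $H(r)$ | $0.1003$ | $0.1577$ | $0.2920$ | $0.2718$ |
| $f_1(r)$ | $0.1902$ | $0.1356$ | $-0.0618$ | $-0.2139$ |
| $f_2(r)$ | $0.0824$ | $0.0279$ | $-0.0742$ | $-0.2258$ |
| $f_3(r)$ | $0.0824$ | $0.1216$ | $0.0063$ | $0.0204$ |

Only the last row involves a maximization, namely of the concave function $\ln x-\alpha\ln(r+x)-\kappa x$. For $r\in\{0,\rho\}$, we bound its maximum by $K$. For $r=1$, its derivative changes sign in $[2.71,2.72]$, and the tangent at $2.71$ bounds the maximum by $-0.16729$. For $r=5/2$, the derivative changes sign in $[2.90,2.91]$, and the tangent at $2.90$ gives $-0.26178$.

In every column, the entries for $H$ and $f_3$ add up to at most $0.2983$, which settles the third term of (5). The row for $f_2$ lies below the row for $f_1$. So it remains to bound $H(r)+q\big(f_1(r)+\delta(q)r\big)$, using the tabulated values.

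- **$r=0$.** The expression is at most $0.1003+0.1902=0.2905$.

- **$r=\rho$.** Here $\delta(q)\rho\le\mu\rho(1-q)\le0.1356(1-q)$. The expression is at most $0.1577+0.1356\,q(2-q)\le0.2933$.

- **$r=1$.** Expanding $\delta$ and using $q^2\ge0.6q-0.09$ gives
$$\delta(q)\le0.101-0.028q-0.071q^2\le0.1074-0.0706q.$$
The expression is therefore at most
$$0.292+q(0.0456-0.0706q)\le0.292+\frac{0.0456^2}{4\cdot0.0706}<0.2994.$$

- **$r=5/2$.** Since $\delta(q)\le0.101$, we have $-0.2139+\frac52\delta(q)\le-0.0618+\delta(q)$. Also $0.2718<0.292$, so the bound for $r=1$ applies.

This proves (5), and with it Theorem 5.1. ∎

## 6 Putting the Pieces Together

*Proof of Theorem 1.1.* Let $\varepsilon=10^{-4}$. Compute $y$ by Theorem 2.1, and compute $v'$ and a normalized market $(X,p)$ by Lemma 2.3. Run Steps 1–3 on $v'$ and $y$ to obtain an allocation $Z$. Return whichever of $X$ and $Z$ has the larger Nash welfare.

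To work with rational numbers, we round down the quantities $\ln v_i'(g)$ and $\psi(r_i)$ and the slopes, with enough precision that $\Phi(z^0)$ drops by at most $\varepsilon n$. Polynomially many bits suffice. Parts 2 and 3 of Lemma 3.6 remain true, so Lemmas 4.1–4.3 still apply and give

$$\sum_i\ln v_i'(Z_i)\ge\Phi(z^0)-\varepsilon n.$$

Since $u+w=1$, Theorem 5.1 shows that the better of $X$ and $Z$ has log Nash welfare at least $\mathrm{LP}(y)-0.2994-\varepsilon$, with both sides evaluated under $v'$.

Scaling each $v_i$ by $s_i$ shifts both sides equally, so passing back from $v'$ to $v$ costs at most $4\varepsilon$. Passing from $\mathrm{LP}(y)$ to $\mathrm{LP}^*$ costs at most $\varepsilon$. The total loss is at most $0.2994+6\varepsilon=0.3$. Every step is deterministic and takes polynomial time. ∎

**Remark 6.1.** The natural final statement would be that the integrality gap equals the lower bound $2^{1/4}$ of [BFH+26], with a matching algorithm. We have neither proved nor refuted this. Our rounding credits a heavy configuration with only one of its goods, and the analysis compensates by putting more than half of its weight on the market allocation. A substantially better ratio seems to require a rounding that treats such configurations more carefully.
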